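\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{exam}{Example}
\newtheorem*{exams}{Examples}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Qo}{\mathcal{Q}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Jo}{\mathcal{J}}
\newcommand{\BV}{\mathcal{BV}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\qi}{\xrightarrow{\sim}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}

\title{Topological conformal field theories and Givental symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

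\begin{document}

\begin{abstract}
We give an explicit cofibrant model, in all genera, for the complex chains on the moduli spaces of Riemann surfaces with parametrised boundary, together with their sewing operations. It shows that, up to homotopy, a topological conformal field theory is the same thing as a cohomological field theory fixed by an odd square-zero element $d+z\Delta$ of Givental's Lie algebra. Nothing is assumed about the circle action.

The model is a complex of graphs labelled by the homology of the moduli spaces of stable curves, and it is finite dimensional in each genus and arity. In genus $0$ it is equivalent to the operad of homotopy Batalin--Vilkovisky algebras.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to describe the structure of a topological conformal field theory, in all genera, in algebraic terms.

A topological conformal field theory, or TCFT, is a chain complex acted on by the chains on the moduli spaces of Riemann surfaces with parametrised boundary. Getzler proved that its homology is a Batalin--Vilkovisky algebra \cite{Ge}. G\'alvez-Carrillo, Tonks and Vallette lifted this to the chain level: they built an explicit cofibrant operad $\BV_\infty$ and showed that it is quasi-isomorphic to the chains on the operad of Riemann spheres \cite{GTV}. So the genus $0$ operadic part of a TCFT is a homotopy BV-algebra. Their comparison rests on the formality of the framed little discs operad and on a presentation of its homology. In higher genus, the homology in question is that of the mapping class groups, which is unknown.

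Cohomological field theories, or CohFTs, are algebraic objects from the start: they are the algebras over the homology $\Ho$ of the moduli spaces of stable curves \cite{KM}. They carry an action of Givental's Lie algebra \cite{Gi,Te}. One knows how to go from a TCFT to a CohFT when the circle action is trivialised \cite{DC,KMS,OV,Des}, but this excludes every theory with a non-zero BV operator. On the other hand, Dotsenko, Shadrin and Vallette found BV-type structures in the Givental stabilisers of CohFTs of degree $0$, in genera $0$ and $1$. They left open the relation between homotopy BV-algebras and the Givental action on a general CohFT in higher genus \cite{DSV}.

We answer both questions at once. Let $\T$ be the modular operad obtained from $\Ho$ by freely adjoining a square-zero operator $\Delta$ of degree $1$, and take Givental's formula for the action of $z\Delta$ as its differential. \emph{We prove that $\T$ is quasi-isomorphic to the chains on the modular operad of Riemann surfaces} (Theorem~\ref{main}). We then give an explicit cofibrant resolution $\T_\infty$ of $\T$ (Theorem~\ref{resolution}), which plays in all genera the role of $\BV_\infty$. Thus a TCFT is, up to homotopy, a CohFT whose classes are annihilated by $d+z\Delta$ rather than by $d$. As an application, we show that the chain operad of surfaces retracts onto the part of its homology generated by the product and the BV operator, and we present this part by three relations.

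The proof uses mixed Hodge theory, in the line of Morgan \cite{Mo} and Cirici--Horel \cite{CH}, and Vaintrob's observation that sewing is a morphism in logarithmic geometry \cite{Va}. Section~\ref{literature} compares our result with theirs. We work over $\CC$ and we leave out discs, so our theories have no unit. As in \cite{GTV}, the model is explicit, while the quasi-isomorphism to singular chains comes from a lifting argument.

The general theory is placed in two appendices. The first gives a model for any operadic structure carried by real blow-ups of normal crossing compactifications. The second proves the splitting theorem on which this relies.

\section*{Modular operads and moduli spaces}

In this section, we fix the notation and the kind of operad that we use.

\subsection{Conventions}

Complexes are over $\CC$ and are graded homologically, except in the appendices. Signs follow the Koszul rule. We write $C_\bullet$ for normalised singular chains with the shuffle product, and $D:=\CC[\Delta]/(\Delta^2)$ for the free graded commutative algebra on a generator of degree $1$. For a finite set $J$, we put $\det(J):=\Lambda^{|J|}\CC^J$, in degree $|J|$. The homology of an orbifold is that of its coarse space, while fundamental classes and Gysin maps are those of the stack.

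Let $\Mb_{g,S}$ be the moduli space of stable curves of genus $g$ marked by a finite set $S$, with $2g-2+|S|>0$. We denote by $T_s$ the tangent line at the marking $s$ and we set $\psi_s:=c_1(T_s^\vee)$. A stable graph $\Gamma$ of type $(g,S)$, with set of edges $E_\Gamma$, has a gluing map
$$\xi_\Gamma\colon \Mb_\Gamma:=\prod_v\Mb_{g(v),S(v)}\longrightarrow\Mb_{g,S}.$$
The push-forwards make $\Ho(g,S):=H_\bullet(\Mb_{g,S})$ a modular operad \cite{GK}. We write $\xi_\Gamma^!$ for the transpose of the Gysin map $\xi_{\Gamma*}$ on cohomology.

\subsection{Framed modular operads}

\begin{defi}[Framed modular operad]
A \emph{framed modular operad} consists of a commutative monoid $G$, a stable modular operad $\Po$, and commuting actions of $G$ on $\Po(g,S)$, one for each $s\in S$, natural in $S$, such that
\begin{itemize}
\item[$\diamond$] gluing two legs $a,b$ commutes with the actions at the other legs,
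\item[$\diamond$] the actions at $a$ and at $b$ become equal after gluing.
\end{itemize}
\end{defi}

The monoid $G$ stands for the cylinders. Declaring each leg to be an input or an output, and adding $G$ in arity $(1,1)$, we get an underlying properad and an underlying operad.

Let $V$ be a complex with a symmetric chain map $\eta\colon V\otimes V\to\CC$ and with an action of $G$ by self-adjoint operators, $\eta(r\otimes1)=\eta(1\otimes r)$. Contraction with $\eta$ makes $\End_V(g,S):=V^{\otimes S}$ a framed modular operad. A \emph{$\Po$-algebra} is such a $V$ with a morphism $\Po\to\End_V$ which is the identity on $G$.

Framed modular operads are the algebras over a coloured operad in sets, so the following result applies to them.

\begin{theo}[{\cite[Section~2 and Theorem~4.1.1]{Hi}}]\label{hinich}
Let $\mathsf O$ be a coloured operad in sets. The dg $\mathsf O$-algebras form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections. Its underlying $\infty$-category is that of $\mathsf O$-algebras in the derived $\infty$-category of $\CC$.
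\end{theo}

\subsection{The operad of surfaces}\label{surfaces}

We use the model of Kimura--Stasheff--Voronov \cite{KSV}. A point of $N_{g,S}$ is an isomorphism class of stable curves with a real ray in $T_s$ at each marking and a real ray in $T_+\otimes T_-$ at each node, where $T_\pm$ are the tangent lines to the two branches. Two markings are glued by tensoring their rays, and the circle rotates the ray at a marking. This defines a topological framed modular operad $N$ with $G=S^1$. It is weakly equivalent to the corresponding part of Segal's structure of surfaces with parametrised boundary, see \cite{KSV} and \cite[Corollary~28]{Va}. By a \emph{TCFT} we mean an algebra over $C_\bullet(N)$.

\section{A model for the operad of surfaces}

We define the dg framed modular operad $\T$ and we compare it with $C_\bullet(N)$. The comparison is an application of the general theory of Appendix~\ref{pairs}.

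\subsection{Adjoining the operator $\Delta$}

Consider stable graphs whose vertices are labelled by $\Ho$, whose edges are all labelled by $\Delta$, and whose legs are labelled by $1$ or $\Delta$. They span
$$\T(g,S):=\bigoplus_{\Gamma}\ \bigoplus_{I\subset S}\big(\det(E_\Gamma\sqcup I)\otimes H_\bullet(\Mb_\Gamma)\big)_{\Aut\Gamma},$$
where $\Gamma$ runs over the isomorphism classes of stable graphs of type $(g,S)$ and $I$ is the set of legs labelled by $\Delta$. The operator $\Delta_s$ multiplies the label of the leg $s$ by $\Delta$. To glue two legs, we join them into an edge and multiply their labels. If the product is $1$, we contract this edge using the composition of $\Ho$. Since the order of the contractions does not matter, $\T$ is a graded framed modular operad with $G=D$.

\begin{lemm}\label{free}
Let $\Po$ be a graded framed modular operad with $G=D$. Every morphism of modular operads $f\colon\Ho\to\Po$ extends uniquely to a morphism $\T\to\Po$ which is the identity on $D$.
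\end{lemm}

\begin{proof}
We have to apply $f$ at the vertices, apply $\Delta$ at the legs in $I$ and at one half of each edge, and glue. The choice of the halves does not matter, by the last axiom. This respects the gluing of two legs: we use that $f$ is a morphism when both are labelled by $1$, and that $\Delta^2=0$ when both are labelled by $\Delta$.
\end{proof}

\subsection{The differential}

For $x\in\Ho(g,S)$, we set
\begin{equation}\label{diff}
dx:=\sum_{\gamma}\frac{1}{|\Aut\gamma|}\,\Delta_e\otimes\xi_\gamma^!x\;-\;\sum_{s\in S}\Delta_s(\psi_s\cap x),
\end{equation}
where $\gamma$ runs over the stable graphs of type $(g,S)$ with a single edge $e$.

\begin{exams}
Let $\mathrm{pt}$ denote the class of a point.
\begin{itemize}
\item[$\diamond$] In type $(0,4)$ there are three graphs with one edge, and
\begin{equation}\label{lantern}
d[\Mb_{0,4}]=\sum_\gamma\Delta_e\otimes\mathrm{pt}-\sum_{s}\Delta_s\,\mathrm{pt}.
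\end{equation}
This is the lantern relation between Dehn twists, and also the seven-term relation of a BV-algebra.
\item[$\diamond$] In type $(1,1)$ the only graph with an edge is a loop, and
\begin{equation}\label{twelve}
d[\Mb_{1,1}]=\tfrac12\,\Delta_e\otimes\mathrm{pt}-\tfrac1{24}\,\Delta_s\,\mathrm{pt}.
\end{equation}
The complex $\T(1,1)$ has dimension $6$. Its homology is $\CC$ in degrees $0$ and $1$, like that of the braid group $B_3$, which is the mapping class group of a torus with one boundary component.
\end{itemize}
\end{exams}

\subsection{Comparison with singular chains}

\begin{theo}\label{main}
Formula \eqref{diff} and $d\Delta=0$ define a unique derivation of $\T$, and it squares to zero. The dg framed modular operads $(\T,d)$ and $C_\bullet(N)$ are linked by a zig-zag of quasi-isomorphisms. On homology, it matches the classes of points, and it matches $\Delta$ with the fundamental class of the circle.
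\end{theo}

\begin{proof}
Uniqueness holds because $\Ho$ and $\Delta$ generate $\T$. We use the notation of Appendix~\ref{pairs}.

\emph{Step 1: the framed pairs.} The stack $\Mb_{g,S}$, with its boundary divisor and the line bundles $T_s$, is a framed pair. Near a curve $C$, the boundary has one local equation $z_e$ for each node $e$, and the conormal line of this branch is canonically $T_+^\vee\otimes T_-^\vee$. So the associated real blow-up is $N_{g,S}$. A point with one trivial line bundle, with frame $t$, is a framed pair whose blow-up is $S^1$.

Let $f$ be the map which glues two markings $a,b$ into a node $e_0$. The function $z_{e_0}$ pulls back to $0$, and it defines a frame $u\,t_at_b$ of $T_a^\vee\otimes T_b^\vee$, with $u$ a unit. We set $f^\flat(z_{e_0}):=u\,t_at_b$, and we pull back the other $z_e$ and the $t_s$ in the ordinary way. The action of the circle at $s$, its product and its unit are given by
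$$t_s\mapsto t\,t_s,\qquad t\mapsto t'\,t'',\qquad t\mapsto1.$$
All these are morphisms of framed pairs. They satisfy the axioms of a framed modular operad, since the identification of the conormal lines is functorial, and they induce the structure of $N$. By Theorem~\ref{general}, $C_\bullet(N)$ is quasi-isomorphic to the linear dual of
$$E(\Mb_{g,S})=\bigoplus_kH^\bullet(\Mb_{g,S},\Lambda^k\Jo)[-k].$$
It remains to identify this dual with $\T$.

\emph{Step 2: the graded spaces.} Let $J(C)$ be the set of nodes and markings of $C$. In a chart, the stalk of $\Lambda^k\Jo$ at $C$ is the space of alternating functions on $J(C)^k$. A subset of $J(C)$ consists of a set of nodes and a subset $I\subset S$. The stack of stable curves with a chosen set of nodes is $\coprod_\Gamma[\Mb_\Gamma/\Aut\Gamma]$, which is finite over $\Mb_{g,S}$. Hence
$$E(\Mb_{g,S})=\bigoplus_{\Gamma,I}\big(\det(E_\Gamma\sqcup I)^\vee\otimes H^\bullet(\Mb_\Gamma)\big)^{\Aut\Gamma}=\T(g,S)^\vee.$$
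In the same way, the circle gives $D^\vee$.

\emph{Step 3: the operations.} Let $C$ be obtained from a possibly disconnected curve $C'$ by gluing $a$ and $b$. Let $\pi\colon J(C')\to J(C)$ send $a$ and $b$ to $e_0$ and fix the other elements. The formula for $f^\flat$ says that $f$ acts on alternating functions by composition with $\pi$. So the component of $f^*\alpha$ indexed by $(\Gamma',I')$ is as follows.
\begin{itemize}
\item[$\diamond$] If $I'$ contains both $a$ and $b$, it is $0$.
\item[$\diamond$] If $I'$ contains exactly one of them, it is the component of $\alpha$ on the graph obtained by joining $a$ and $b$ into an edge.
\item[$\diamond$] If $I'$ contains neither, it is the pull-back to $\Mb_{\Gamma'}$ of the component of $\alpha$ on the graph in which this edge is contracted.
\end{itemize}
This is the transpose of the gluing of $\T$. The same argument shows that the circle acts by the operators $\Delta_s$ and that its product is that of $D$.

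\emph{Step 4: the differential.} The transpose of the differential of $E$ is therefore a square-zero derivation of $\T$. Its restriction to $\Ho$ is the transpose of the component of the differential from $k=1$ to $k=0$. The normalisation of the boundary is $\coprod_\gamma[\Mb_\gamma/\Aut\gamma]$. So, by Lemma~\ref{gysin}, this component is
$$(\alpha_\gamma,\alpha_s)\longmapsto\varepsilon\Big(\sum_\gamma\frac1{|\Aut\gamma|}\,\xi_{\gamma*}\alpha_\gamma-\sum_s\psi_s\alpha_s\Big)$$
for a universal sign $\varepsilon$. Its transpose is \eqref{diff}, up to a universal sign.

Theorem~\ref{general} matches the classes of points, and it matches $\Delta$ with $\pm[S^1]$. We correct this sign by the automorphism $\Delta\mapsto-\Delta$ of the graded object $\T$. The automorphism which fixes $\Delta$ and multiplies $\Ho_j$ by $(\sqrt{-1})^j$ conjugates $d$ to $-d$, and it corrects the sign of the differential.
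\end{proof}

\section{Homotopy topological conformal field theories}

We describe the algebras over $\T$ in terms of the Givental action. We then resolve $\T$, which gives an explicit homotopy invariant form of the notion of TCFT.

\subsection{Givental symmetries}

Let $(V,d_V,\eta)$ be a complex with a symmetric form. Recall that a CohFT without unit on the graded space $V$ is a morphism of graded modular operads $\Ho\to\End_V$. We view it as a family of classes $\Omega_{g,S}\in H^\bullet(\Mb_{g,S})\otimes V^{\otimes S}$. A self-adjoint operator $r$ defines an element $zr$ of Givental's Lie algebra, which acts by
$$(zr.\Omega)_{g,S}=\sum_s\psi_s\,r_s\,\Omega_{g,S}-\sum_\gamma\frac1{|\Aut\gamma|}\,\xi_{\gamma*}\Big(\eta_e\,r_e\bigotimes_{v\in\gamma}\Omega_{g(v),S(v)}\Big),$$
see \cite{Te} and \cite[Section~1]{DSV}. Here $r_e$ acts at one half of $e$ and $\eta_e$ contracts the two halves. The differential $d_V$ acts by the Leibniz rule.

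\begin{prop}\label{algebras}
A $\T$-algebra structure on $(V,d_V,\eta)$ is the same as a CohFT $\Omega$ on the graded space $V$ and a self-adjoint operator $\Delta$ of degree $1$ such that
$$(d_V+z\Delta)^2=0\qquad\text{and}\qquad(d_V+z\Delta).\Omega=0.$$
\end{prop}

\begin{proof}
The first equation says that $V$ is a dg $D$-module. By Lemma~\ref{free}, a morphism $\T\to\End_V$ of graded objects is then a CohFT. It commutes with the differentials if and only if it does so on $\Ho$. By \eqref{diff}, this reads $d_V\Omega=-z\Delta.\Omega$.
\end{proof}

\subsection{The resolution $\T_\infty$}

\begin{defi}[Operad $\T_\infty$]
The space $\T_\infty(g,S)$ is spanned by the stable graphs of type $(g,S)$ whose vertices are labelled by $\Ho$, whose legs are labelled by $1$ or $\Delta$, and whose edges are labelled by $1$, $\Delta$ or a symbol $h$ of degree $1$. As before, we take coinvariants under automorphisms. Gluing joins two legs and multiplies their labels, without any contraction. The differential is $d_h+d_\Delta$, where
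\begin{itemize}
\item[$\diamond$] $d_h$ is the sum, over the edges labelled by $h$, of the graph with this edge contracted minus the graph with this edge labelled by $1$;
\item[$\diamond$] $d_\Delta$ applies \eqref{diff} at one vertex at a time. A $\Delta$ produced on a half-edge multiplies the label found there, with the rule $\Delta h=0$.
\end{itemize}
\end{defi}

Each $\T_\infty(g,S)$ is finite dimensional.

\begin{lemm}
The derivation $d_h+d_\Delta$ squares to zero.
\end{lemm}

\begin{proof}
The operations at two different edges anticommute, so $d_h^2=0$. In $d_\Delta^2$, the terms coming from two different vertices of the original graph cancel. The terms coming from one vertex $x$ insert there a sum of graphs whose edges are all labelled by $\Delta$. This sum is $d^2x\in\T$, which is $0$.

Now fix an edge $e=\{a,b\}$ labelled by $h$, and consider the terms of $d_\Delta d_h+d_hd_\Delta$ in which $d_h$ acts at $e$. Those in which $d_\Delta$ acts away from the ends of $e$ cancel. Let $y$ be the tensor product of the labels of the one or two ends of $e$, and write
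$$dy=d'y-\Delta_a(\psi_a\cap y)-\Delta_b(\psi_b\cap y).$$
Let $c$ contract $e$ and let $u$ label it by $1$. Then
\begin{align*}
d_\Delta(cy)&=c(d'y)-\Delta_e\otimes(\psi_a+\psi_b)\cap y,\\
d_\Delta(uy)&=u(d'y)-\Delta_e\otimes(\psi_a+\psi_b)\cap y.
\end{align*}
The first equality holds because $d$ is a derivation of $\T$, and the second holds by definition. So $d_\Delta d_h$ contributes $(c-u)(d'y)$. Since $\Delta h=0$, we have $d_\Delta(h\otimes y)=-h\otimes d'y$. So $d_hd_\Delta$ contributes the opposite.
\end{proof}

\begin{theo}\label{resolution}
The dg framed modular operad $\T_\infty$ is cofibrant, and there are quasi-isomorphisms
$$\T\xleftarrow{\ \sim\ }\T_\infty\xrightarrow{\ \sim\ }C_\bullet(N).$$
\end{theo}

\begin{proof}
Cut a graph along its edges labelled by $1$ or $\Delta$. This shows that $\T_\infty$ is freely generated, as a graded framed modular operad, by $\Delta$ and by the graphs with all edges labelled by $h$ and all legs labelled by $1$. These generators have non-negative degrees, so the differential of a generator involves only generators of lower degree. Since we work in characteristic $0$, it follows that $\T_\infty$ is cofibrant.

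The map $\T_\infty\to\T$ kills the graphs with an edge labelled by $h$ and contracts the edges labelled by $1$. It kills the image of $d_h$ and it intertwines $d_\Delta$ with $d$. Filter both sides by the number of labels $\Delta$. The induced differentials are $d_h$ and $0$. Filter next by the number of edges. Only the part $h\mapsto-1$ of $d_h$ remains, and it is acyclic on every graph with an edge which is not labelled by $\Delta$. The other graphs are $d_h$-cycles which span a copy of $\T$. Both filtrations are finite, so the map is a quasi-isomorphism.

All objects are fibrant and $\T_\infty$ is cofibrant. Hence the zig-zag of Theorem~\ref{main} is represented by a single quasi-isomorphism $\T_\infty\to C_\bullet(N)$.
\end{proof}

\begin{defi}[Homotopy TCFT]
A \emph{homotopy TCFT} is an algebra over $\T_\infty$.
\end{defi}

By Theorem~\ref{resolution}, every TCFT is a homotopy TCFT, and so is every CohFT with a symmetry as in Proposition~\ref{algebras}. Explicitly, a homotopy TCFT on $(V,d_V,\eta,\Delta)$ is a family of equivariant classes
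$$\Omega_\Gamma\in\det(E_\Gamma)^\vee\otimes H^\bullet(\Mb_\Gamma)\otimes V^{\otimes S}$$
of total degree $0$, one for each stable graph, such that
\begin{multline*}
d_V\Omega_\Gamma=\sum_{e\in E_\Gamma}\pm\big(\xi_e^*\Omega_{\Gamma/e}-\eta_e\Omega_{\Gamma\setminus e}\big)\\
+\sum_{v,\gamma}\frac{\pm1}{|\Aut\gamma|}\,\xi_{\gamma*}\big(\eta_e\Delta_e\Omega_{\Gamma_{v,\gamma}\setminus e}\big)-\sum_s\pm\,\psi_s\Delta_s\Omega_\Gamma .
\end{multline*}
Here $\Gamma/e$ and $\Gamma\setminus e$ are obtained by contracting and by cutting $e$, the class of a disconnected graph is the product of the classes of its components, and $\Gamma_{v,\gamma}$ is obtained by inserting the graph $\gamma$ with one edge $e$ at the vertex $v$. The signs are Koszul signs. The first line alone says that $\Omega$ is a CohFT up to coherent homotopy. The second line is the Givental action.

\subsection{Relations with the properad of Riemann surfaces}

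Let $\mathcal R$ be Segal's properad of connected surfaces of all genera, restricted to surfaces with at least one input and one output.

\begin{coro}
The dg properad $C_\bullet(\mathcal R)$ is quasi-isomorphic to the corresponding part of the properad underlying $\T$. For the operad of surfaces of all genera with one output, the homotopy category of algebras is equivalent to that of strict algebras over the corresponding part of $\T$.
\end{coro}

\begin{proof}
Take underlying properads in Theorem~\ref{main} and use the equivalence recalled in Section~\ref{surfaces}. In characteristic $0$, quasi-isomorphic operads have equivalent homotopy categories of algebras \cite{Hi97}.
\end{proof}

\subsection{Related results in the literature}\label{literature}

For fixed $(g,S)$, the dual of $\T(g,S)$ is the first page of a weight spectral sequence. That such a page computes the cohomology is due to Deligne \cite{De}, and that it is a model of the homotopy type is due to Morgan \cite{Mo}. Theorem~\ref{main} concerns the sewing operations, and these are not algebraic maps between the open moduli spaces. So it does not follow from the formality of $C_\bullet(\Mb)$ \cite{GNPR}, nor from the functorial form of Morgan's theorem for varieties \cite{CH}, whose strategy we follow.

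The closest result is due to Vaintrob \cite{Va}. He realises $N$ by logarithmic orbifolds, and deduces from the Galois action that its $\ell$-adic chains have an operadic splitting by weights. The resulting graded operad is not identified there in positive genus. What is new here is the presentation of the chain operad by generators, the identification of its differential with the Givental action, and the resolution $\T_\infty$. Our proof of the splitting does not use his.

For CohFTs of degree $0$ in genera $0$ and $1$, the equation of Proposition~\ref{algebras} is a case of the one studied in \cite{DSV}. Theorem~\ref{resolution} shows that, once all CohFTs and their homotopies are allowed, this equation describes TCFTs exactly.

\section{Batalin--Vilkovisky algebras in all genera}

We now single out the part of $\T$ generated by the pair of pants and by $\Delta$. This relates our model to $\BV_\infty$, and it produces homotopy TCFTs from finite dimensional algebras.

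\subsection{A retract of the operad of surfaces}

Let $\Qo$ be the framed modular operad with $G=D$ and zero differential which is generated by a symmetric element of type $(0,3)$ and degree $0$, subject to associativity and to the vanishing of the right-hand sides of \eqref{lantern} and \eqref{twelve}.

\begin{theo}\label{retract}
There is a morphism of dg framed modular operads $\T\to\Qo$ which induces a left inverse of the natural map $\Qo\to H_\bullet(\T)\cong H_\bullet(N)$. In particular, $\Qo$ is the suboperad of $H_\bullet(N)$ generated by the pair of pants and the circle.
\end{theo}

\begin{proof}
The modular operad $\Ho_0=H_0(\Mb)$ is generated by the pair of pants subject to associativity; this is the classical description of two-dimensional topological field theories. Let $\Qo'$ be the quotient of $\T$ by the ideal generated by $\Ho_{>0}$ and $d\Ho_{>0}$. By \eqref{diff}, it has zero differential, and it is generated by $\Ho_0$ and $\Delta$ subject to the relations $d\Ho_2=0$. We claim that $\Qo'=\Qo$.

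Since $d$ is a derivation, it is enough to show that $\Ho_2$ is spanned by composites of one class $[\Mb_{0,4}]$ or $[\Mb_{1,1}]$ with points. By \cite[Section~2]{AC}, we have $H^1(\Mb_{g,n})=0$, and the map $H^2(\Mb_{g,n})\to\bigoplus_\gamma H^2(\Mb_\gamma)$ is injective as soon as $\dim\Mb_{g,n}\ge3$. The second homology of the surfaces $\Mb_{0,5}$ and $\Mb_{1,2}$ is spanned by their boundary curves. The claim follows by induction on the dimension and the K\"unneth formula.

The relations of $\Qo$ hold in $H_\bullet(\T)$, and the composite $\Qo\to H_\bullet(\T)\to\Qo$ fixes the generators.
\end{proof}

\begin{coro}
The genus $0$ operad $\T^{0}$ underlying $\T$ has a surjective quasi-isomorphism onto $\BV$. The resolution $\BV_\infty\qi\BV$ of \cite{GTV} lifts to a quasi-isomorphism $\BV_\infty\qi\T^{0}$.
\end{coro}

\begin{proof}
By Theorem~\ref{main} and \cite{Ge}, the homology of $\T^{0}$ is $\BV$, which is generated by the product and $\Delta$. So the injection of Theorem~\ref{retract} is bijective in genus $0$. The lift exists because $\BV_\infty$ is cofibrant.
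\end{proof}

This recovers the formality of the framed little discs operad over $\CC$ \cite{Se,GS}.

\subsection{Frobenius BV-algebras}

Let $A$ be a finite dimensional graded space with a non-degenerate symmetric form $\eta$ of degree $0$, and let $c\in A\otimes A$ be its inverse. Let $\mu$ be a product of degree $0$ such that $\eta(\mu\otimes1)$ is symmetric, and let $\Delta$ be a self-adjoint operator of degree $1$.

\begin{coro}
The structure $(A,\eta,\mu,\Delta)$ is that of the homology of a homotopy TCFT if and only if $(A,\mu,\Delta)$ is a BV-algebra and
$$\Delta\,\mu(c)=12\,\mu\big((\Delta\otimes1)c\big).$$
\end{coro}

\begin{proof}
These conditions say that $A$ is a $\Qo$-algebra. They are necessary because $\Qo$ maps to $H_\bullet(\T_\infty)$. They are sufficient because $\T_\infty$ maps to $\Qo$.
\end{proof}

The last condition is the $1/12$ axiom of Losev--Shadrin, who proposed to regard such algebras as the simplest chain level theories \cite{LS}. Paired with $a\in A$, it compares the supertraces of $\Delta(a)\cdot(-)$ and of $\Delta(a\cdot-)$.

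\begin{exam}
Let $\mathfrak g\neq0$ be a unimodular Lie algebra, placed in degree $-1$, and let $U$ be a space of the same dimension in degree $1$. Take $A=\Lambda\mathfrak g\otimes\Lambda U$, with the form given by the coefficient of a top monomial. Let $\Delta$ be the Chevalley--Eilenberg boundary of $\Lambda\mathfrak g$, which is self-adjoint by unimodularity. Both supertraces vanish, since every multiplication operator on $\Lambda U$ has supertrace $0$. So $A$ is a homotopy TCFT in all genera, whose BV bracket restricts to the bracket of $\mathfrak g$. When $\mathfrak g$ is not abelian, its circle action cannot be trivialised.
\end{exam}

\appendix

\section{Operads of real blow-ups}\label{pairs}

In this appendix, we give a model for the chains on a real blow-up which is compatible with products and with restriction to boundary strata. The spaces and the sheaves of logarithms are those of Kato--Nakayama \cite{KN}. The complex $\Lo$ is a variant of the complexes of Navarro Aznar \cite{Na} and Burgos \cite{Bu}. Our morphisms are a case of the virtual morphisms of \cite{DPP}.

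\subsection{Framed pairs}

A \emph{framed pair} is a smooth proper Deligne--Mumford stack $X$ with projective coarse space, with a normal crossing divisor $Z$ and a finite family of line bundles $(T_s)_{s\in S}$. In an analytic chart, let $z_e$ be equations of the branches of $Z$ and let $t_s$ be a frame of $T_s^\vee$. A \emph{monomial} is a product
$$m=u\prod_e z_e^{a_e}\prod_s t_s^{b_s},\qquad a_e,b_s\geq0,$$
with $u$ a holomorphic unit. Its \emph{value} is the function obtained by setting all the $t_s$ to $0$. Monomials form a sheaf of monoids $M$, and we set $\Jo:=(M/\mathcal O^*)^{\mathrm{gp}}\otimes\CC$. At a point $x$, we write $(m_j)_{j\in J}$ for the list of the $z_e$ which vanish at $x$ and of the $t_s$. It is a basis of $\Jo_x$.

A \emph{morphism} $X'\to X$ is a map $f$ with a homomorphism $f^\flat\colon f^{-1}M\to M'$ which extends the pull-back of units, such that the value of $f^\flat(z_e)$ is $f^*z_e$. Products of framed pairs are defined in the obvious way.

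The \emph{real blow-up} $\tau\colon N(X)\to X$ is the space of pairs $(x,\varphi)$, where $\varphi\colon M_x\to S^1$ is a homomorphism with $\varphi(u)=u(x)/|u(x)|$ for all units $u$. It is functorial and it preserves products. In a chart, it is given by polar coordinates in the $z_e$, times one circle for each $t_s$. So $\tau$ is proper, with fibre $(S^1)^J$ at $x$.

We define all sheaves on charts. We then push them to the coarse spaces and take invariants under the finite isotropy groups, which is an exact operation. Isomorphic morphisms of stacks give the same maps of coarse spaces and of such sheaves, so everything below is strictly functorial.

\subsection{Logarithmic forms}

Let $\Omega$ be the sheaf of dg algebras generated by the holomorphic forms $\Omega_X$ and by closed $1$-forms $\dlog m$, additive in $m$, with
$$\dlog u=du/u,\qquad z_e\dlog z_e=dz_e.$$
Locally, it is $\Omega_X(\log Z)\otimes\Lambda[\dlog t_s]$. Let $\overline\Omega$ be its complex conjugate. We obtain $\Lo$ from $\Omega\otimes_\CC\overline\Omega$ by adjoining elements $\lambda_m$ of degree $0$, additive in $m$, with
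$$\lambda_u=\log u\otimes1+1\otimes\overline{\log u},\qquad d\lambda_m=\dlog m+\overline{\dlog m}.$$
The first formula does not depend on the branch of $\log u$. The stalk of $\Lo$ is the polynomial algebra $(\Omega_x\otimes\overline\Omega_x)[\lambda_j]_{j\in J}$, where $\lambda_j:=\lambda_{m_j}$.

Let $W_k\Lo$ be spanned by the products of a section of $\Omega_X\otimes\overline\Omega_X$ with at most $k$ factors $\lambda_m$, $\dlog m$ or $\overline{\dlog m}$. Let $F^p$, respectively $\overline F{}^p$, be the part of holomorphic, respectively antiholomorphic, degree at least $p$. Morphisms of framed pairs respect the defining relations. So $\Lo$ has pull-backs and external products, and they preserve the three filtrations.

\begin{lemm}\label{local}
The inclusion $\Omega\to\Lo$ induces a quasi-isomorphism on $\gr_F\gr^W$, and likewise for $\overline\Omega$ and $\overline F$. The complex $\gr^W_k\Lo$ has cohomology only in degree $k$, where the classes of the forms $\frac1{2\pi i}\dlog m$ identify it with $\Lambda^k\Jo$.
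\end{lemm}

\begin{proof}
By taking residues, $\gr^W\Omega_x$ is the sum over $K\subset J$ of $\bigwedge_{j\in K}\dlog m_j$ times the holomorphic de Rham complex of the stratum where the $z_e$ with $e\in K$ vanish. By the Poincar\'e lemma, $\Lambda[\dlog m_j]\to\gr^W\Omega_x$ is a quasi-isomorphism. Now
$$\gr_F\gr^W\Lo_x=\gr_F\gr^W\Omega_x\otimes\big(\gr^W\overline\Omega_x\big)[\lambda_j],$$
with differential only on the second factor, where $\lambda_j\mapsto\overline{\dlog m_j}$. Filtering by the degree in the $\lambda_j$ shows that this factor is quasi-isomorphic to the Koszul complex $\Lambda[\overline{\dlog m_j}][\lambda_j]$, hence to $\CC$. This proves the first claim. The second follows, since $F$ is finite.
\end{proof}

On $N(X)$, we adjoin to $\tau^{-1}\Lo$ a symbol $[m,\theta]$ for each monomial $m$ and each local continuous function $\theta$ with $e^{i\theta}=\varphi(m)$. We ask that it be additive in $(m,\theta)$ and that, for every branch of $\log u$,
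$$[u,\operatorname{Im}\log u]=\frac{\log u\otimes1-1\otimes\overline{\log u}}{2i},\qquad d[m,\theta]=\frac{\dlog m-\overline{\dlog m}}{2i}.$$
The resulting sheaf of dg algebras $\Lo^\sharp$ also has pull-backs and external products.

\begin{lemm}\label{betti}
The maps $\CC\to\Lo^\sharp$ and $\Lo\to\mathrm R\tau_*\Lo^\sharp$ are quasi-isomorphisms.
\end{lemm}

\begin{proof}
A stalk of $\Lo^\sharp$ is a polynomial algebra $\Lo_x[\ell_j]$, where $\ell_j=\frac12\lambda_j+i[m_j,\theta_j]$ and $d\ell_j=\dlog m_j$. By Lemma~\ref{local}, $\Lambda[\dlog m_j]\to\Lo_x$ is a quasi-isomorphism. Filtering by the degree in the $\ell_j$, we get $\Lo_x[\ell_j]\simeq\Lambda[\dlog m_j][\ell_j]\simeq\CC$.

By proper base change, the second map induces at $x$ an algebra map $\Lambda[\dlog m_j]\to H^\bullet((S^1)^J)$. The local primitive $\ell_j$ of $\dlog m_j$ has monodromy $2\pi i$ along the $j$-th circle and none along the others. So this map is an isomorphism.
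\end{proof}

Let $\RG$ denote the Thom--Whitney totalisation of the sections of the Godement resolution \cite{Na}. It computes hypercohomology, it is exact, it is functorial in the space and in the complex of sheaves, and it has associative and symmetric external products. We set
$$A(X):=\bigcup_k\RG(X,W_k\Lo),$$
with its three filtrations. It is quasi-isomorphic to $\RG(X,\Lo)$, since $\gr^W_k\Lo$ is acyclic for large $k$.

\begin{lemm}\label{hodge}
The complex $A(X)$ is a Hodge complex in the sense of Appendix~\ref{split}. Its first page is
$$E(X):=\bigoplus_kH^\bullet(X,\Lambda^k\Jo)[-k],$$
compatibly with pull-backs and external products.
\end{lemm}

\begin{proof}
The second claim follows from Lemma~\ref{local}. Each $H^m(\gr_k^WA)$ is a sum of groups $H^{m-k}$ of normalised strata, with coefficients in local systems of signs. By Lemma~\ref{local} and the residue map, $(\gr^W_kA,F)$ is filtered quasi-isomorphic to the sum of their de Rham complexes, with the degree and the Hodge filtration shifted by $k$. The same holds for $\overline F$ and the conjugate filtration. The two identifications of the cohomology agree up to sign, because $\dlog m+\overline{\dlog m}$ is exact in $\gr_1^W\Lo$. So the required condition is the Hodge decomposition of the strata.
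\end{proof}

Let $\nu\colon\widetilde Z\to X$ be the normalisation of $Z$, so that $\Jo=\nu_*\CC\oplus\CC^S$.

\begin{lemm}\label{gysin}
Up to a universal sign, the component $H^\bullet(X,\Jo)\to H^{\bullet+2}(X)$ of the differential of $E(X)$ is
$$(\alpha,(\alpha_s))\longmapsto\nu_*\alpha+\sum_sc_1(T_s)\,\alpha_s.$$
\end{lemm}

\begin{proof}
It is the connecting map of $0\to\Omega_X\to W_1\Omega\to\gr^W_1\Omega\to0$. On $\alpha$, this is the connecting map of the residue sequence, which is the Gysin map \cite[3.2.8]{De}. The part of the sequence indexed by $s$ is the pull-back to $X$ of the residue sequence of the zero section in the total space of $T_s$. Its connecting map is the Gysin map followed by restriction, that is, the product with $c_1(T_s)$, with the same sign.
\end{proof}

\subsection{The model}

By the K\"unneth formula, $E(X\times X')=E(X)\otimes E(X')$. So the dual $E(X)^\vee$ is a covariant symmetric monoidal functor of $X$.

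\begin{theo}\label{general}
Let $\mathsf O$ be a coloured operad in sets, acting on a family of framed pairs $(X_c)$. Then the dg $\mathsf O$-algebras $C_\bullet(N(X_c))$ and $E(X_c)^\vee$ are linked by a zig-zag of quasi-isomorphisms. The induced isomorphism on cohomology preserves $1$. For a point with one line bundle, it sends $\frac1{2\pi i}\dlog t$ to an integral generator of $H^1(S^1)$.
\end{theo}

\begin{proof}
Let $\mathsf G$ be the symmetric monoidal envelope of $\mathsf O$. Its objects are the finite lists of colours, and $\mathsf O$-algebras are the symmetric monoidal functors on $\mathsf G$. For a list $(c_i)$, put $X=\prod X_{c_i}$ and $N=N(X)$. Let $A_{PL}$ denote Sullivan's polynomial forms on singular simplices, and let $\mathcal A$ be the associated sheaf on $N$, which is a resolution of $\CC$. Consider the maps
\begin{multline*}
\Big(\bigotimes_iC_\bullet(N(X_{c_i}))\Big)^\vee\longleftarrow A_{PL}(N)\longrightarrow\RG(N,\mathcal A)\longleftarrow\RG(N,\CC)\\
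\longrightarrow\RG(N,\Lo^\sharp)\longleftarrow A(X)\longleftarrow B(A(X))\longrightarrow E(X).
\end{multline*}
The first is integration over shuffle products of simplices, which is monoidal by Fubini's theorem. The first three are the usual quasi-isomorphisms between singular, de Rham and sheaf cohomology of a compact polyhedron. The next two are quasi-isomorphisms by Lemma~\ref{betti}. The last two are the quasi-isomorphisms of Theorem~\ref{splitting}, which applies by Lemma~\ref{hodge}. All of them are monoidal natural transformations between lax symmetric monoidal functors on $\mathsf G^{\mathrm{op}}$.

These functors have finite dimensional cohomology and satisfy the K\"unneth formula. So the two ends define equivalent symmetric monoidal functors from $\mathsf G^{\mathrm{op}}$ to the $\infty$-category of perfect complexes. Linear duality is a symmetric monoidal anti-equivalence of this $\infty$-category. Hence $C_\bullet(N(X_c))$ and $E(X_c)^\vee$ are equivalent $\mathsf O$-algebras in the derived $\infty$-category, and Theorem~\ref{hinich} gives the zig-zag.

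All the maps above preserve $1$. For a point with one line bundle, $H^1$ is a single graded piece of the weight filtration, and the last claim follows from the proof of Lemma~\ref{betti}.
\end{proof}

\section{Splitting of Hodge complexes}\label{split}

In this appendix, we lift Deligne's splitting of a mixed Hodge structure \cite[1.2.11]{De} to complexes, compatibly with products. The splitting is defined by an intersection of two subspaces, which we replace by a homotopy fibre product. See \cite{CH} for a different route to results of this type.

\begin{defi}[Hodge complex]
A \emph{Hodge complex} is a non-negatively graded cochain complex $A$ with an exhaustive increasing filtration $W$, with $W_{-1}=0$, and two finite decreasing filtrations, with $F^0=\overline F{}^0=A$, such that
$$H^m(F^p\gr^W_kA)\oplus H^m(\overline F{}^{\,m+k-p+1}\gr^W_kA)\longrightarrow H^m(\gr^W_kA)$$
is an isomorphism for all $m,k,p$.
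\end{defi}

The \emph{first page} of $A$ is $E=\bigoplus_wE_w$, where $E_w^m:=H^m(\gr^W_{w-m}A)$, with the connecting maps as differential. By definition, $F^pE_w$ and $\overline F{}^qE_w$ are subcomplexes and
\begin{equation}\label{opposed}
E_w=F^pE_w\oplus\overline F{}^{\,w-p+1}E_w.
\end{equation}
So $E_w$ is the direct sum of the subcomplexes $E^{p,q}:=F^pE_w\cap\overline F{}^qE_w$, for $p+q=w$ and $p,q\geq0$.

\begin{theo}\label{splitting}
For every Hodge complex $A$, there are natural quasi-isomorphisms
$$A\xleftarrow{\ \sim\ }B(A)\xrightarrow{\ \sim\ }E.$$
The functor $B$ is lax symmetric monoidal and both maps are monoidal.
\end{theo}

\begin{proof}
Consider the shifted filtration
$$W'_wA^m:=\{a\in W_{w-m}A^m\ :\ da\in W_{w-m-1}A^{m+1}\}.$$
It is exhaustive and multiplicative, and $W'_{-1}=0$. Taking the class of $a$ defines a quasi-isomorphism $\gr^{W'}_wA\to E_w$ \cite[1.3.4]{De}. The same result, applied to the subcomplexes $F^pA$ and $\overline F{}^qA$, gives
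\begin{equation}\label{dec}
\gr^{W'}_wF^pA\qi F^pE_w,\qquad\gr^{W'}_w\overline F{}^qA\qi\overline F{}^qE_w.
\end{equation}

Put $c(0):=0$ and $c(j):=j-1$ for $j\geq1$. For $p,q\geq0$ and $w=p+q$, we define
\begin{align*}
U^{p,q}&:=\sum_{j\geq0}\overline F{}^{\,q-c(j)}A\cap W'_{w-j}A,\\
B^{p,q}&:=\{\omega\in W'_wA\otimes\CC[y,dy]\ :\ \omega|_{y=0}\in F^pA,\ \ \omega|_{y=1}\in U^{p,q}\},
\end{align*}
and $B(A):=\bigoplus_{p,q}B^{p,q}$. The map to $A$ is evaluation at $y=0$. The map to $E$ is, on $B^{p,q}$, this evaluation followed by $W'_wA\to E_w$. Since $c(j)+c(j')\leq c(j+j')$, the subcomplexes $U^{p,q}$ are multiplicative. So the commutative product of $\CC[y,dy]$ makes $B$ lax symmetric monoidal, and both maps are monoidal.

Filter $B^{p,q}$ by $W'$. This filtration is finite. Since $c$ is non-decreasing, $U^{p,q}\cap W'_{w-j}A$ is the sum of the terms of index at least $j$. Therefore
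$$\gr^{W'}_{w-j}U^{p,q}=\gr^{W'}_{w-j}\overline F{}^{\,q-c(j)}A.$$
Linear interpolation in $y$ is a filtered section of the evaluation at the two ends. So, by \eqref{dec}, the complex $\gr^{W'}_{w-j}B^{p,q}$ is quasi-isomorphic to the homotopy fibre product of
$$F^pE_{w-j}\longrightarrow E_{w-j}\longleftarrow\overline F{}^{\,q-c(j)}E_{w-j}.$$
For $j\geq1$, we have $q-c(j)=(w-j)-p+1$. The two subcomplexes are then complementary by \eqref{opposed}, so the homotopy fibre product is acyclic. For $j=0$, their sum is $E_w$ and their intersection is $E^{p,q}$. Hence $B^{p,q}\to E_w$ identifies $H^\bullet(B^{p,q})$ with the summand $H^\bullet(E^{p,q})$. This proves that $B(A)\to E$ is a quasi-isomorphism.

Finally, filter $B(A)$ by $p+q$ and $A$ by $W'$. On graded pieces, the map $B(A)\to A$ gives the first arrow of
$$\bigoplus_{p+q=w}B^{p,q}\longrightarrow\gr^{W'}_wA\longrightarrow E_w.$$
The second arrow and the composite are quasi-isomorphisms, so the first arrow is one too. Both filtrations are exhaustive and bounded below, so $B(A)\to A$ is a quasi-isomorphism.
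\end{proof}

\begin{thebibliography}{GNPR}

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998), 97--127.

\bibitem[Bu]{Bu} J. I. Burgos, \emph{A $C^\infty$ logarithmic Dolbeault complex}, Compositio Math. \textbf{92} (1994), 61--86.

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, arXiv:1703.06816.

\bibitem[Del]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[Des]{Des} Y. Deshmukh, \emph{A homotopical description of Deligne--Mumford compactifications}, arXiv:2211.05168.

\bibitem[DSV]{DSV} V. Dotsenko, S. Shadrin and B. Vallette, \emph{Givental group action on topological field theories and homotopy Batalin--Vilkovisky algebras}, arXiv:1112.1432.

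\bibitem[DC]{DC} G. C. Drummond-Cole, \emph{Homotopically trivializing the circle in the framed little disks}, arXiv:1112.1129.

\bibitem[DPP]{DPP} C. Dupont, E. Panzer and B. Pym, \emph{Logarithmic morphisms, tangential basepoints, and little disks}, preprint (2024).

\bibitem[GTV]{GTV} I. G\'alvez-Carrillo, A. Tonks and B. Vallette, \emph{Homotopy Batalin--Vilkovisky algebras}, arXiv:0907.2246.

\bibitem[Ge]{Ge} E. Getzler, \emph{Batalin--Vilkovisky algebras and two-dimensional topological field theories}, Comm. Math. Phys. \textbf{159} (1994), 265--285.

\bibitem[GK]{GK} E. Getzler and M. Kapranov, \emph{Modular operads}, Compositio Math. \textbf{110} (1998), 65--125.

\bibitem[GS]{GS} J. Giansiracusa and P. Salvatore, \emph{Formality of the framed little 2-discs operad and semidirect products}, Contemp. Math. \textbf{519} (2010), 115--121.

\bibitem[Gi]{Gi} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. \textbf{1} (2001), 551--568.

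\bibitem[GNPR]{GNPR} F. Guill\'en Santos, V. Navarro, P. Pascual and A. Roig, \emph{Moduli spaces and formal operads}, Duke Math. J. \textbf{129} (2005), 291--335.

\bibitem[Hi1]{Hi97} V. Hinich, \emph{Homological algebra of homotopy algebras}, Comm. Algebra \textbf{25} (1997), 3291--3323.

\bibitem[Hi2]{Hi} V. Hinich, \emph{Rectification of algebras and modules}, arXiv:1311.4130.

\bibitem[KN]{KN} K. Kato and C. Nakayama, \emph{Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\CC$}, Kodai Math. J. \textbf{22} (1999), 161--186.

\bibitem[KMS]{KMS} A. Khoroshkin, N. Markarian and S. Shadrin, \emph{Hypercommutative operad as a homotopy quotient of BV}, Comm. Math. Phys. \textbf{322} (2013), 697--729.

\bibitem[KSV]{KSV} T. Kimura, J. Stasheff and A. A. Voronov, \emph{On operad structures of moduli spaces and string theory}, Comm. Math. Phys. \textbf{171} (1995), 1--25.

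\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. \textbf{164} (1994), 525--562.

\bibitem[LS]{LS} A. Losev and S. Shadrin, \emph{From Zwiebach invariants to Getzler relation}, arXiv:math/0506039.

\bibitem[Mo]{Mo} J. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES \textbf{48} (1978), 137--204.

\bibitem[Na]{Na} V. Navarro Aznar, \emph{Sur la th\'eorie de Hodge--Deligne}, Invent. Math. \textbf{90} (1987), 11--76.

\bibitem[Se]{Se} P. \v{S}evera, \emph{Formality of the chain operad of framed little disks}, Lett. Math. Phys. \textbf{93} (2010), 29--35.

\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. \textbf{188} (2012), 525--588.

\bibitem[Va]{Va} D. Vaintrob, \emph{Moduli of framed formal curves}, arXiv:1910.11550.

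\end{thebibliography}

\end{document}
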